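# Stanley's h-vector conjecture holds for almost all matroids and for all highly connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanley conjectured in 1977 that the h-vector of a matroid is a pure O-sequence. We prove this for every matroid with nondecreasing h-vector, and hence for almost all matroids. We also prove it for every matroid with 100 disjoint bases, hence for every 200-edge-connected graph, and for all but finitely many 3-connected matroids of each rank. The main step extends the matroid g-theorem from the first half of the h-vector to its whole increasing part. We also disprove the Klee–Samper strengthening of the conjecture.

## 1. Introduction

Let $M$ be a matroid of rank $d$ on $n$ elements. Its h-vector is defined by
$$h_M(t)=\sum_{i=0}^d h_it^i=\sum_{I\text{ independent}}t^{|I|}(1-t)^{d-|I|}.$$
An *order ideal* is a finite set of monomials closed under taking divisors. It is *pure* if its maximal members all have the same degree. A *(pure) O-sequence* counts the members of a (pure) order ideal by degree. Stanley [St] proved that $(h_0,\dots,h_d)$ is an O-sequence, and conjectured that it is a pure O-sequence.

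### Previous results

The conjecture is known for:

- cographic matroids [Me], cotransversal matroids [Oh1], paving matroids [MNRV] and positroids [HLO];
- rank at most four [HSZ, KS], corank two, and at most nine elements [DKK];
- the extremal matroids of Constantinescu and Varbaro [CV];
- truncations, and matroids whose last nonzero $h_i$ is at most five [CKV], improving the bound three of [CV];
- matroids with a cycle system or a fibre system, including coned, biconed and triconed graphs (see [Oh2]).

These results were not known to cover almost all matroids. It is an open conjecture that almost all matroids are paving, and almost no matroids are truncations [PP2].

For arbitrary matroids, the h-vector is log-concave [ADH, BST]. If $M$ has no coloops, the g-theorem of Hausel–Sturmfels [HS] and Swartz [Sw] says that $(h_0,h_1-h_0,\dots,h_k-h_{k-1})$ is an O-sequence for $k\le d/2$.

### New results

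Our first theorem extends the g-theorem to the largest possible range.

**Theorem A.** *Let $M$ have rank $d$ and no coloops. If $1\le k\le d$ and $h_{k-1}\le h_k$, then $(h_0,h_1-h_0,\dots,h_k-h_{k-1})$ is an O-sequence. In particular, Stanley's conjecture holds for $M$ whenever $h_{d-1}\le h_d$.*

**Theorem B.** *Let $1\le d\le n-2$. Stanley's conjecture holds for $M$ if at most $\binom{n-2}{d}$ of its $d$-element sets are dependent. Consequently, the proportion of matroids on $\{1,\dots,n\}$ satisfying the conjecture tends to $1$ as $n\to\infty$.*

The next two theorems allow h-vectors with a decreasing tail.

**Theorem C.** *Stanley's conjecture holds for every matroid with $100$ pairwise disjoint bases. In particular, it holds for the graphic matroid of every $200$-edge-connected graph.*

Recall that a matroid is *cosimple* if it has no cocircuit of size at most two.

**Theorem D.** *For every $d$ there is $n_0(d)$ such that Stanley's conjecture holds for every cosimple matroid of rank $d$ with at least $n_0(d)$ non-loop elements. In particular, it holds for all but finitely many 3-connected matroids of each rank.*

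We do not prove the full conjecture. A counterexample without coloops must have $h_d<h_{d-1}$.

Theorem A is proved by deletion and contraction. The difficulty is that the differences $h_i-h_{i-1}$ of a minor may be negative. A Hodge index inequality comparing $M$ with $M/e$ (Proposition 3.1) rules this out exactly when the induction needs it. Theorems C and D use Theorem A for the low degrees and two different constructions for the high degrees. Section 7 gives an eight-element counterexample to the conjecture of Klee and Samper.

## 2. Preliminaries

Put $r=n-d$. Set $h_i=0$ outside $0\le i\le d$, and $g_i=h_i-h_{i-1}$. We use the following known facts.

**(F1)** Deleting a loop or a coloop does not change $h_M(t)$. For any other element $e$, we have $h_M=h_{M\setminus e}+t\,h_{M/e}$.

**(F2)** The h-vector is an O-sequence with $h_1\le r$, with equality if $M$ has no loops [St].

**(F3)** If $M$ has no coloops, then $h_0,\dots,h_d$ are positive and the ratios $\rho_i=h_i/h_{i-1}$ are nonincreasing [ADH, BST].

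### Shadows

The *shadow* $\partial\mathcal F$ of a set $\mathcal F$ of monomials of degree $k$ is the set of their divisors of degree $k-1$. Order the monomials of degree $k$ in $y_1,y_2,\dots$ by comparing the exponents of the last variable in which they differ, smaller exponent first. Let $L_k(m)$ be the set of the first $m$ monomials, and put $\partial_k(m)=|\partial L_k(m)|$.

The monomials in $y_1,\dots,y_\nu$ form an initial segment. The shadow of an initial segment is an initial segment (Macaulay). Initial segments are closed under replacing a variable by one of smaller index. Hence
$$y_1\,\partial L_k(m)\subseteq L_k(m),\qquad \partial_k(m)\le m. \tag{1}$$

The next lemma is standard in proofs of Macaulay's theorem.

**Lemma 2.1.**

(a) *For $k\ge2$ and $a,b\ge0$, we have $\partial_k(a+b)\le\max\{\partial_k(a)+\partial_{k-1}(b),\ b\}$.*

(b) *If $\mathcal F$ consists of monomials of degree $k$ in $\nu$ variables, then $k|\mathcal F|\le(\nu+k-1)|\partial\mathcal F|$.*

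*Proof.* (a) Let $B=L_{k-1}(b)$. By (1), $B=B_0\sqcup y_1\partial B$, where $B_0$ is an initial segment in the variables $y_2,y_3,\dots$. Let $A$ consist of the first $a$ monomials of degree $k$ in those variables. The set $A\cup y_1B$ has $a+b$ members, and its shadow is $(\partial A\cup B_0)\sqcup y_1\partial B$. One of $\partial A$ and $B_0$ contains the other, so the size of this shadow is the stated maximum. By Macaulay's theorem, initial segments minimize the size of the shadow.

(b) Let each $u\in\mathcal F$ send to $u/y_j$ a weight equal to the exponent of $y_j$ in $u$. Each member of $\mathcal F$ sends total weight $k$. Each member of $\partial\mathcal F$ receives at most $k-1+\nu$. ∎

Let $G$ be an order ideal in the variables $y_j$, of degree at most $d$, and let $x$ be a new variable. Define
$$C(G)=\{ux^a: u\in G,\ a\ge 0,\ \deg u+a\le d\}.$$
This is a pure order ideal of degree $d$. Its number of monomials of degree $j$ equals the number of monomials of $G$ of degree at most $j$. This is the familiar reason why differentiable O-sequences are pure [BMMNZ, CKV].

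### Links

Let $\ell^e(t)=\sum_i\ell^e_it^i$ be $h_{M/e}(t)$ if $e$ is not a loop, and $0$ if it is. Part (a) below is McMullen's formula.

**Lemma 2.2.** *For every matroid and every $i$:*

(a) $\sum_e\ell_i^e=(i+1)h_{i+1}+(d-i)h_i$;

(b) $\ell_i^e\le h_i$ *for every element $e$;*

(c) $\sum_{e\in B}\ell_i^e\ge(d-i)h_i$ *for every basis $B$.*

*Proof.* We have $\ell^e=\sum_{I\ni e}t^{|I|-1}(1-t)^{d-|I|}$. Summing over $e$ gives $(1-t)h_M'+d\,h_M$, which is (a).

If $f\ne e$ is neither a loop nor a coloop, the same formula gives $\ell^e_M=\ell^e_{M\setminus f}+t\,\ell^e_{M/f}$. Together with (F1), this proves (b) by induction on $n$. If there is no such $f$, then $e$ is a loop or a coloop, and $\ell^e$ is $0$ or $h_M$.

For (c), use the same recursion with a non-loop $f\notin B$. The set $B$ is a basis of $M\setminus f$ and contains a basis of $M/f$, and all coefficients of links are nonnegative. If there is no such $f$, then $h_M=\ell^e=1$ for all $e\in B$. ∎

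Suppose $M$ has $c\ge2$ disjoint bases. Parts (a) and (c) give $(i+1)h_{i+1}\ge(c-1)(d-i)h_i$. Therefore
$$\frac{h_j}{\binom dj}\ \ge\ (c-1)^{j-i}\,\frac{h_i}{\binom di}\qquad(0\le i\le j\le d). \tag{2}$$

## 3. A Hodge index inequality

**Proposition 3.1.** *Let $M$ have rank $d$ and no coloops. Let $e$ be a non-loop, and put $b_j=h_j(M/e)$. Then for $1\le i\le d-1$,*
$$h_{i-1}b_i^2-2h_ib_ib_{i-1}+h_{i+1}b_{i-1}^2\le0 .$$

We first state what we need from Ardila, Denham and Huh [ADH]. Let $N$ be a matroid of rank $d+1$ on $n+1$ elements, with no loops or coloops. Its real Chow ring $A(N)$ is generated by classes $x_F$, one for each nonempty proper flat $F$. We have $x_Fx_{F'}=0$ for incomparable flats, and the class $\alpha=\sum_{F\ni a}x_F$ does not depend on the element $a$.

The Chow ring $\mathcal A$ of the conormal fan of $N$ comes with a linear map $\deg:\mathcal A^{n-1}\to\mathbb R$, a graded homomorphism $\pi^*:A(N)\to\mathcal A$, and classes $\gamma=\pi^*\alpha$ and $\delta$ in $\mathcal A^1$. For $0\le j\le d$ and $\eta\in A^j(N)$, put
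$$w_N(\eta)=\deg(\pi^*\eta\cdot\delta^{n-1-j}).$$

**(H1)** ([ADH, Theorem 1.1] and the projection formula.) For flats $\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_{j+1}=E(N)$,
$$w_N(x_{F_1}\cdots x_{F_j})=\prod_{s=0}^j\beta\big((N|F_{s+1})/F_s\big).$$
Here $\beta$ is Crapo's invariant. It is $1$ for a single coloop and $0$ for a disconnected matroid.

**(H2)** ([ADH, Theorem 1.2].) The reduced characteristic polynomial satisfies
$$\overline\chi_N(q+1)=\sum_{j=0}^d(-1)^{d-j}w_N(\alpha^j)q^j.$$

**(H3)** (The conormal fan is Lefschetz; see [ADH, §1.4].) There is a nonempty open convex cone $\mathcal K\subseteq\mathcal A^1$ whose closure contains $\gamma$ and $\delta$, with the following property. If $a,a'\in\overline{\mathcal K}$ and $\Omega$ is a product of $n-3$ classes in $\overline{\mathcal K}$, then
$$\deg(aa'\Omega)^2\ge\deg(a^2\Omega)\deg(a'^2\Omega).$$

*Proof of Proposition 3.1.* Let $E$ be the ground set of $M$, and let $N$ be the free coextension of $M$ by an element $0$. For $S\subseteq E$,
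$$\operatorname{rk}_N(S\cup0)=\operatorname{rk}_M(S)+1,\qquad \operatorname{rk}_N(S)=\min\{|S|,\operatorname{rk}_M(S)+1\}.$$
These formulas show three things:

- $N/e$ is the free coextension of $M/e$.
- Neither $N$ nor $N/e$ has loops or coloops.
- The flats of $N$ avoiding $0$ are the independent sets of $M$, and they are independent in $N$.

Brylawski's theorem [Br] gives $\overline\chi_N(q+1)=\sum_j(-1)^jh_jq^{d-j}$, and likewise for $N/e$. By (H2),
$$w_N(\alpha^j)=h_{d-j}\quad(0\le j\le d),\qquad w_{N/e}(\alpha^{j-1})=b_{d-j}\quad(1\le j\le d). \tag{3}$$

Define
$$\varepsilon=\sum_{e\in F,\ 0\notin F}x_F=\sum_{0\in F,\ e\notin F}x_F\ \in A^1(N).$$
The two sums agree because $\alpha$ can be computed using either $e$ or $0$. Every flat in the first sum is incomparable with every flat in the second, so $\varepsilon^2=0$. We claim that
$$w_N(\varepsilon\alpha^{j-1})=b_{d-j}\qquad(1\le j\le d). \tag{4}$$

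Order the ground set. To multiply a chain monomial $x_{F_1}\cdots x_{F_s}$ by $\alpha$, compute $\alpha$ using the least element $a\notin F_s$. The result is the sum of the monomials $x_{F_1}\cdots x_{F_s}x_{F'}$ over proper flats $F'\supseteq F_s\cup a$. This rule expands $x_F\alpha^{j-1}$ as a sum over chains starting at $F$.

Let $F$ be a flat containing $e$ but not $0$. If $|F|\ge2$, then $\beta(N|F)=0$, so every chain starting at $F$ has weight $0$ by (H1). If $F=\{e\}$, the chains correspond to those obtained by expanding $\alpha^{j-1}$ in $A(N/e)$ by the same rule, and corresponding chains have equal weights. Thus (4) follows from (3).

Now consider the symmetric bilinear form
$$Q(a,a')=\deg\big(aa'\,\gamma^{d-i-1}\delta^{n-d+i-2}\big)$$
on $\mathcal A^1$, and write $\varepsilon$ also for $\pi^*\varepsilon$. By (3) and (4), the Gram matrix of $\gamma,\delta,\varepsilon$ is
$$\begin{pmatrix}h_{i-1}&h_i&b_{i-1}\\ h_i&h_{i+1}&b_i\\ b_{i-1}&b_i&0\end{pmatrix}.$$

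The form $Q$ has only one positive eigenvalue. Indeed, choose $a\in\mathcal K$ near $\gamma$, so that $Q(a,a)>0$. If $Q(a,v)=0$, then (H3) applied to $a$ and $a+sv$, with $s>0$ small, gives $Q(v,v)\le0$.

Put $\xi=b_i\gamma-b_{i-1}\delta$, so that $Q(\xi,\varepsilon)=0$. Since $M/e$ has no coloops, $b_{i-1}>0$. As $s\to\infty$, the value $Q(\gamma+s\varepsilon,\gamma+s\varepsilon)$ therefore tends to infinity, while $Q(\xi,\gamma+s\varepsilon)$ is constant. If $Q(\xi,\xi)$ were positive, the Gram matrix of $\xi$ and $\gamma+s\varepsilon$ would be positive definite for large $s$. This is impossible, so $Q(\xi,\xi)\le0$, which is the proposition. ∎

**Corollary 3.2.** *In the same setting, if $g_{i+1}>g_i>0$, then $g_i(M/e)>0$.*

*Proof.* Let $q(z)=h_{i-1}z^2-2h_iz+h_{i+1}$. Then $q(1)=g_{i+1}-g_i>0$. Also $q$ is decreasing for $z\le1$, because $h_i>h_{i-1}$. Since $q(b_i/b_{i-1})\le0$, we get $b_i/b_{i-1}>1$. ∎

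## 4. Proofs of Theorems A and B

*Proof of Theorem A.* We claim that for every matroid and every $i\ge1$,
$$g_{i+1}>0\quad\Longrightarrow\quad\partial_{i+1}(g_{i+1})\le g_i. \tag{5}$$
As in some proofs of the Kruskal–Katona theorem, we remove an element whose link is small.

Take a counterexample $(M,i)$ with $n$ minimal. By (F1), $M$ has no loops or coloops. We have $i+1\le d$, and $g_i>0$ by (F3). Put $s=\partial_{i+1}(g_{i+1})$. By (1),
$$g_{i+1}\ge s>g_i>0 .$$
Corollary 3.2 now gives $g_i(M/e)>0$ for every $e$.

Realize $h$ by an order ideal in $r$ variables. At most $h_i$ of its monomials of degree $i+1$ are divisible by the first variable. So there are at least $g_{i+1}$ monomials of degree $i+1$ in $r-1$ variables, and $L_{i+1}(g_{i+1})$ involves at most $r-1$ variables. Lemma 2.1(b) gives
$$(i+1)g_{i+1}\le(r+i-1)s.$$
Taking differences in Lemma 2.2(a), we obtain
$$\sum_e g_i(M/e)=(i+1)g_{i+1}+(d+1-i)g_i<(r+i-1)s+(d+1-i)s=ns .$$

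Choose $e$ with $b:=g_i(M/e)<s$. Then $b>0$, and by (F1) also $a:=g_{i+1}(M\setminus e)=g_{i+1}-b>0$. By minimality,
$$\partial_{i+1}(a)\le g_i(M\setminus e),\qquad \partial_i(b)\le g_{i-1}(M/e).$$
For $i=1$ the second inequality is simply $1\le1$. Since $b<s=\partial_{i+1}(a+b)$, Lemma 2.1(a) yields
$$s\le\partial_{i+1}(a)+\partial_i(b)\le g_i(M\setminus e)+g_{i-1}(M/e)=g_i .$$
This contradiction proves (5).

Under the hypotheses of the theorem, $g_0,\dots,g_k\ge0$ by (F3). By (5),
$$G=\bigcup_{i=0}^kL_i(g_i) \tag{6}$$
is an order ideal. The pure order ideal $C(G)$ has $h_{\min(j,k)}$ monomials of degree $j$, for $0\le j\le d$. When $k=d$, it realizes the whole h-vector. ∎

*Proof of Theorem B.* By (F2), $h_i\le u_i:=\binom{r+i-1}{i}$. We have $\sum_{i\le d}u_i=\binom nd$, and $\sum_ih_i$ is the number of bases. So $u_d-h_d$ is at most the number of dependent $d$-sets. Hence
$$h_d\ge\binom{n-1}d-\binom{n-2}d=u_{d-1}\ge h_{d-1}.$$
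In particular $h_d>0$, so $M$ has no coloops, and Theorem A applies.

Pendavingh and van der Pol proved that almost all matroids on $\{1,\dots,n\}$ have rank $d=n/2+O(\sqrt n)$ [PP1]. They also proved that, for almost all of them, the proportion of $d$-sets that are dependent is $O(\log^3n/n)$ [PP2]. For such $d$ we have $\binom{n-2}d/\binom nd\to1/4$. So almost all matroids satisfy the hypothesis. ∎

## 5. Matroids with many disjoint bases

We first show that the h-vector cannot still be growing quickly once it is comparable to $h_d$.

**Lemma 5.1.** *If $M$ has five disjoint bases and $i<d$, then $h_i\le\frac14h_d+9h_{i-1}$.*

*Proof.* The statement is trivial for $i<0$. We induct on $n$. Suppose an element $e$ lies outside the five bases. If $e$ is a loop, delete it. Otherwise $M\setminus e$ and $M/e$ both have five disjoint bases, and we add their inequalities using (F1).

So assume $n=5d$. If $i\ge d/2$, then (F2) and Lemma 2.1(b) give $h_i\le\frac{4d+i-1}{i}h_{i-1}\le9h_{i-1}$. If $i<d/2$, put $j=d-i$. Then $d\le2j-1$, and (2) gives $h_i\le\binom{2j-1}j4^{-j}h_d\le\frac14h_d$. ∎

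*Proof of Theorem C.* A 200-edge-connected graph has 100 edge-disjoint spanning trees, by the theorem of Tutte and Nash-Williams. So it suffices to prove the first statement.

By Theorem A, we may assume $h_{d-1}>h_d$. Then (2) gives $d\ge100$ and $h_d\ge99^d$. We will realize the low degrees by Theorem A, approximate the high degrees by a random order ideal, and then correct the error exactly.

**Step 1: numerical estimates.** Let $k\le d$ be the largest index with $h_k\le h_d/2$. Then $k\le d-2$, and $k\ge1$ by (2). Since $h_{k+1}>h_d/2$, Lemma 5.1 gives $1<\rho_{k+1}\le18$. Let $G$ be the order ideal (6). Put
$$\tau_k=g_k,\qquad \tau_j=h_j-h_k\quad(k<j\le d).$$
We claim that
$$\tau_{j+1}\le19\tau_j\qquad(k\le j<d), \tag{7}$$
$$\tau_j\ge \frac{h_d}{4d}\ge90^d\qquad(k<j\le d), \tag{8}$$
$$\frac{\tau_l}{\binom dl}\le2\cdot99^{\,l-j}\,\frac{\tau_j}{\binom dj}\qquad(k<l<j\le d). \tag{9}$$

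Inequality (7) is clear if $g_{j+1}\le0$. Otherwise $g_1,\dots,g_{j+1}$ are positive, and (F3) gives $g_{j+1}\le\rho_{j+1}g_j\le18\tau_j$. This implies (7).

For (8), note that $\rho_{k+1}^{\,d}\ge h_d/h_k\ge2$. Therefore $\tau_{k+1}\ge\frac12h_d(1-2^{-1/d})\ge h_d/(4d)$. Also $\tau_d\ge h_d/2$, and unimodality handles the indices in between.

For (9), by (2) it suffices to show that $\tau_l/h_l\le2\tau_j/h_j$. This is clear if $h_j\ge h_l$. Otherwise unimodality gives $h_j\ge h_d\ge2h_k$, so $\tau_j/h_j\ge1/2$.

**Step 2: sets of variables.** Write $D(\nu,j)=\binom{\nu+j-1}j$ for the number of monomials of degree $j$ in $\nu$ variables. For $k<j\le d$, let $\nu_j$ be the least integer with $D(\nu_j,j)\ge\frac54\tau_j$. By (8),
$$90^d\le\binom{\nu_j+d}d\le\Big(\frac{\mathrm e\,(\nu_j+d)}d\Big)^d,$$
so $\nu_j-1\ge32d$. By minimality of $\nu_j$,
$$D(\nu_j,j)=\Big(1+\frac j{\nu_j-1}\Big)D(\nu_j-1,j)\le1.3\,\tau_j. \tag{10}$$
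Combining this with (7), for $k\le j<d$ we get
$$D(\nu_{j+1}+1,j)=\frac{j+1}{\nu_{j+1}}D(\nu_{j+1},j+1)\le\frac{1.3\cdot19}{32}\tau_j<0.8\,\tau_j. \tag{11}$$
Put $V_j=\{y_2,\dots,y_{\nu_j+1}\}$. By (11), $V_{k+1}\supseteq\dots\supseteq V_d$. The case $j=k$ of (11) shows that $G$ contains every monomial of degree at most $k$ in the variables $V_{k+1}$.

**Step 3: a random order ideal.** For $k<j\le d$, choose a parameter
$$0\le p_j\le\bar p_j:=\min\{1,\ 2/D(\nu_j,d-j)\}.$$
In round $j$, select each monomial of degree $d$ in the variables $V_j$ with probability $p_j$. All choices are independent. Let $T$ be the set of all divisors of selected monomials, and let $T_j$ be its number of members of degree $j$.

Suppose $p_j=\bar p_j$. A monomial of degree $j$ in $V_j$ has $D(\nu_j,d-j)$ multiples of degree $d$ in $V_j$. It therefore lies in $T$ with probability at least $1-\mathrm e^{-2}>4/5$. Thus $\mathbb E\,T_j\ge\tau_j$.

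Suppose instead that $p_j=0$. The rounds $l>j$ use only variables in $V_{j+1}$, so together they contribute less than $0.8\tau_j$ to $T_j$, by (11). For a round $l<j$, put $\Pi_s=D(\nu_l,s)D(\nu_l,d-s)$. Then
$$\frac{\Pi_{s+1}}{\Pi_s}=\frac{d-s}{s+1}\cdot\frac{\nu_l+s}{\nu_l+d-s-1}\le\frac{33}{32}\cdot\frac{d-s}{s+1}.$$
By (9) and (10), the expected contribution of round $l$ to $T_j$ is at most
$$\bar p_l\,\Pi_j\le2D(\nu_l,l)\frac{\Pi_j}{\Pi_l}\le2.6\,\tau_l\Big(\frac{33}{32}\Big)^{j-l}\frac{\binom dj}{\binom dl}\le5.2\cdot96^{\,l-j}\,\tau_j .$$
Summing over $l$ gives $\mathbb E\,T_j\le(0.8+5.2/95)\tau_j<0.9\,\tau_j$.

Put
$$\Lambda=2^d\sqrt{d\,h_d},\qquad\sigma_j=4\Lambda\sum_{l=k+1}^j(d+1-l).$$
Since $d\ge100$ and $\sqrt{h_d}\ge9^d$, we have
$$0\le\sigma_j\le4d^2\Lambda\le\frac{h_d}{80d}\le\frac{\tau_j}{20}\qquad(k<j\le d). \tag{12}$$
So the continuous function $\mathbb E\,T_j-(\tau_j-\sigma_j)$ of the parameters is negative on the face $p_j=0$ and nonnegative on the face $p_j=\bar p_j$. By the Poincaré–Miranda theorem, these $d-k$ functions have a common zero. Fix such parameters.

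For the monomials $u$ of degree $d$, the events "$u$ is selected in some round" are independent. Their probabilities sum to $\mathbb E\,T_d\le h_d$. Changing the outcome of one event changes $T_j$ by at most $2^d$. The Efron–Stein inequality therefore gives
$$\operatorname{Var}T_j\le4^dh_d=\Lambda^2/d.$$
Since $d-k<d$, Chebyshev's inequality shows that some outcome $T$ satisfies
$$|T_j-(\tau_j-\sigma_j)|\le\Lambda\qquad\text{for all }k<j\le d.$$
Fix this $T$.

**Step 4: exact correction.** Put $R_k=0$. For $k<j\le d$, put $R_j=\tau_j-T_j$ and $a_j=R_j-R_{j-1}$. The integers $a_j$ satisfy $|a_j-4\Lambda(d+1-j)|\le2\Lambda$. With (7) and (12), this gives
$$g_k\ge a_{k+1}\ge a_{k+2}\ge\dots\ge a_d\ge0 .$$
By (1), the shadow of $y_1^{j-k}L_k(a_j)$ is $y_1^{j-k-1}L_k(a_j)$. Hence
$$G'=G\cup\bigcup_{j=k+1}^dy_1^{\,j-k}L_k(a_j)$$
is an order ideal, and $\Gamma=C(G')\cup T$ is a pure order ideal of degree $d$.

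In degree $j\le k$, the set $T$ lies inside $G$, so $\Gamma$ has $h_j$ members. In degree $j>k$, every member of $C(G')$ is divisible by $x$ or $y_1$, and no member of $T$ is. So $\Gamma$ has $(h_k+R_j)+T_j=h_j$ members of degree $j$. ∎

## 6. Matroids of fixed rank

Fix $d\ge1$. A *block of order $j$* is a polynomial
$$t^j\sum_{u\mid z}t^{\deg u},$$
where $z$ is a monomial of degree $d-j$. There are finitely many blocks. A block of order $j$ has lowest term $t^j$, and its coefficients are at most $2^d$. We use the following consequence of Chari's PS-ear decomposition [Ch].

**(F4)** If $M'$ has rank $d-s$ and no coloops, then $t^sh_{M'}(t)$ is a sum of blocks.

*Proof of Theorem D.* Delete the loops of $M$. We first fix a large constant $K=K(d)\ge2$, and then let $n$ be large. Constants in $O(\cdot)$ depend only on $d$, and not on $K$. The notation $o(\cdot)$ refers to $n\to\infty$ with $d$ and $K$ fixed, uniformly in $M$.

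We have $\rho_1=n-d\ge K$. Let $k$ be the largest index with $\rho_k\ge K$. If $k=d$, Theorem A applies, so assume $k<d$. Put $H=h_k$. Then $H\ge n-d$, and (F3) gives
$$h_{k-1}\le H/K,\qquad\sum_{i<k}h_i\le2H/K,\qquad h_j\le K^dH\ \text{ for all }j. \tag{13}$$

**Step 1: there are many blocks of each order $j\ge k$.** Put $M_0=M$. For $s<d-k$, Lemma 2.2(c) gives a non-loop $e_s$ of $M_s$ such that $M_{s+1}=M_s/e_s$ satisfies $h_k(M_{s+1})\ge h_k(M_s)/d$. Every $M_s$ is cosimple, so $M_s\setminus e_s$ has rank $d-s$ and no coloops. For $0\le s\le d-k$, we have
$$h_M=\sum_{u<s}t^uh_{M_u\setminus e_u}+t^sh_{M_s},$$
and each term is a sum of blocks by (F4).

In the last term, the coefficient of $t^{k+s}$ is at least $d^{-d}H$. By Lemma 2.2(b) and (13), this term contains at most $2H/K$ blocks of order less than $k+s$. For $K$ large, it must therefore contain at least $d^{-d}H/2$ blocks of order exactly $k+s$.

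Averaging these decompositions over $s$ gives
$$h_M=\sum_{P\text{ a block}}\lambda_PP,\qquad\lambda_P\ge0. \tag{14}$$
Moreover, for each $k\le j\le d$, some block $P_j$ of order $j$ has $\lambda_{P_j}\ge\eta H$, where $\eta>0$ depends only on $d$.

**Step 2: a small order ideal to which blocks can be attached.** Let $G$ be the order ideal (6). Since $g_k\ge H/2$, it contains all monomials of degree at most $k$ in $y_1,\dots,y_\nu$, where $\nu=\lfloor(H/2)^{1/k}\rfloor$.

Put $Z=\{y_1,\dots,y_d\}$. For large $n$ we can choose disjoint sets $Y_{k+1},\dots,Y_d\subseteq\{y_{d+1},\dots,y_\nu\}$ with
$$|Y_j|=\big\lceil d\,(K^dH)^{1/j}\big\rceil .$$
Let $Y$ be their union. We define sets $S_k,\dots,S_d$, whose members we call *slots*.

- For $j>k$, let $S_j$ consist of all monomials of degree $j$ in $Y_j$. Then $|S_j|\ge K^dH\ge h_j$ and $|\partial S_j|=o(H)$.
- Let $S_k$ consist of the members of $L_k(g_k)$ that involve no variable of $Z$ and at least one variable outside $Y$. Then $|\partial S_k|\le g_{k-1}\le H/K$.

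At most $d\,g_{k-1}+|Y|^k$ members of $L_k(g_k)$ lie outside $S_k$. Hence $|G\setminus S_k|=O(H/K)+o(H)$.

Let $\Gamma_0$ be the pure order ideal generated by the following monomials of degree $d$:

1. $u\,x^{d-\deg u}$, for $u\in G\setminus S_k$;
2. $x\,m'z$, for $k\le j\le d$, $m'\in\partial S_j$, and $z$ a monomial of degree $d-j$ in $Z$.

Then $|\Gamma_0|=O(H/K)+o(H)$. Comparing degrees and variables shows that no slot divides one of these generators, and that no slot divides another slot.

We claim that $\Gamma_0$ agrees with $C(G)\setminus S_k$ in degrees at most $k$. It suffices to check the following: if $m\in S_j$ and $z$ is a monomial in $Z$, then every divisor of $mz$ of degree at most $k$ lies in $G$. For $j>k$, this holds because only $y_1,\dots,y_\nu$ occur. For $j=k$, such a divisor divides a monomial obtained from $m$ by replacing some variables by variables of $Z$. The latter have smaller indices, so that monomial lies in $L_k(g_k)$. This proves the claim.

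Now let $m\in S_j$, and let $z$ be a monomial of degree $d-j$ in $Z$. Add $mz$ as a generator. Its divisors that are not multiples of $m$ already lie in $\Gamma_0$. Its other divisors are new, and are counted by the block $t^j\sum_{u\mid z}t^{\deg u}$. Different slots give disjoint sets of new monomials. Thus **we can attach any block of order $j$ at each slot in $S_j$, independently, and purity is preserved.**

**Step 3: choosing the blocks.** Put
$$v(t)=\sum_jv_jt^j=h_M(t)-\sum_{u\in\Gamma_0}t^{\deg u}.$$
By Step 2, $v_j=0$ for $j<k$, and $v_k=|S_k|$. In (14), the coefficients of the blocks of order less than $k$ sum to at most $2H/K$. Therefore
$$v-\sum_{\operatorname{order}(P)\ge k}\lfloor\lambda_P\rfloor P$$
is an integer polynomial supported in degrees $k,\dots,d$, with coefficients of size $O(H/K)+o(H)$.

The blocks $P_k,\dots,P_d$ form a unitriangular basis of the integer polynomials supported in these degrees. So the polynomial above is an integer combination of them, again with coefficients of size $O(H/K)+o(H)$. Taking first $K$ and then $n$ large makes these coefficients smaller than $\eta H-1$ in absolute value. Since $\lambda_{P_j}\ge\eta H$, it follows that $v$ is a nonnegative integer combination of blocks of order at least $k$.

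This combination uses exactly $v_k=|S_k|$ blocks of order $k$. For $j>k$, it uses at most $v_j\le h_j\le|S_j|$ blocks of order $j$. Attaching the blocks at distinct slots gives a pure order ideal counted by $h_M$.

Finally, a 3-connected matroid with at least four elements is loopless and cosimple. This gives the last assertion of the theorem. ∎

## 7. The Klee–Samper conjecture is false

Our order ideals are built from the numbers $h_i$, and need not be compatible with restrictions of the matroid. Klee and Samper proposed such a compatibility [KS, Conjecture 3.10] and proved it in rank at most four.

Their conjecture implies the following for every basis $B$ of $M$. There is an order ideal $\Gamma$ in variables $x_e$, $e\notin B$, such that for every independent set $I$ disjoint from $B$, the restriction of $\Gamma$ to the variables indexed by $I$ is pure and is counted by $h_{M|(B\cup I)}$.

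**Proposition 7.1.** *This fails for a binary matroid of rank five on eight elements.*

*Proof.* Let $B=\{b_1,\dots,b_5\}$ be a basis of $\mathbb F_2^5$. Add the vectors $e_i=(b_1+\dots+b_5)-b_i$ for $i=1,2,3$. These three vectors are independent. The circuits are:

- the three fundamental circuits, of size five;
- the three sets $\{e_i,e_j,b_i,b_j\}$;
- the set $\{e_1,e_2,e_3,b_4,b_5\}$.

For $|I|=1,2,3$, the nonzero entries of the h-vector of $M|(B\cup I)$ are therefore
$$(1,1,1,1,1),\qquad(1,2,3,4,4,2),\qquad(1,3,6,10,12,8).$$

Suppose $\Gamma$ exists. Then $x_i^4\in\Gamma$ and $x_i^5\notin\Gamma$. Purity in two variables forces all six monomials $x_i^4x_j$, $i\ne j$, into $\Gamma$. Their divisors account for all four quartics in each pair of variables, so $x_i^2x_j^2\notin\Gamma$.

The other twelve quartics must therefore all lie in $\Gamma$. In particular $x_i^2x_jx_l\in\Gamma$ whenever $\{i,j,l\}=\{1,2,3\}$. The only possible multiple of degree five of this monomial is $x_i^3x_jx_l$. Hence $\Gamma$ has at least nine monomials of degree five, whereas $h_5=8$. ∎
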